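\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\renewcommand*{\leq}{\leqslant} \renewcommand*{\geq}{\geqslant}

\newcommand*{\mC}{\mathbb C} \newcommand*{\mR}{\mathbb R}
\newcommand*{\mT}{\mathbb T} \newcommand*{\mZ}{\mathbb Z}
\newcommand*{\cF}{\mathcal F} \newcommand*{\cG}{\mathcal G}
\newcommand*{\cM}{\mathcal M} \newcommand*{\cN}{\mathcal N}
\newcommand*{\cO}{\mathcal O} \newcommand*{\cT}{\mathcal T}
\newcommand*{\cY}{\mathcal Y}
\newcommand*{\fA}{\mathfrak A} \newcommand*{\fR}{\mathfrak R}
\newcommand*{\fX}{\mathfrak X}
\newcommand*{\tnu}{\widetilde{\nu}}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\re}{Re} \DeclareMathOperator{\im}{Im}

\newtheorem{lem}{Lemma} \newtheorem{thm}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}{Definition}

\begin{document}

\title[Generic instability in reversible systems]%
{Generic equilibria of reversible systems \\ with three or more degrees of
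freedom \\ are Lyapunov unstable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A non-resonant elliptic equilibrium of a reversible vector field is stable to
all orders of perturbation theory, and KAM tori typically fill most of its
neighborhood. We prove that, nevertheless, for a residual set of $C^\infty$
reversible vector fields with $n\geq 3$ degrees of freedom, no symmetric
equilibrium is Lyapunov stable. This is the smooth reversible counterpart of
Arnold's instability conjecture, and no condition on the signs of the
frequencies is needed. Instability remains generic when the whole Taylor
series at the equilibrium is prescribed, and within the class of Newton's
equations with forces even in the velocities. Similar results are obtained for
elliptic cycles and for families of invariant tori. The escaping orbits travel
along a Lyapunov family of cycles, carried by resonances of high order.
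\end{abstract}

\maketitle

\section{Introduction}\label{intro}

\subsection{Reversible Systems and Their Equilibria}

Let $G$ be a smooth involution of a manifold $\cM$. A vector field $X$ is
\emph{reversible} if $G_*X=-X$, and a subset of $\cM$ is \emph{symmetric} if
$G$ maps it onto itself. See \cite{A84,De76,LR98,S86} for the general theory.
Except in Section~\ref{tori}, we assume that $\dim\cM=2n$ and that every
component of $\Fix G$ has dimension $n$. We call $n$ the number of degrees of
freedom. Newton's equations
\begin{equation}
\ddot q=\cF(q,\dot q), \qquad \cF(q,-\dot q)=\cF(q,\dot q), \qquad q\in\mR^n,
\label{eqNewton}
\end{equation}
are of this kind, and all their equilibria are symmetric.

The eigenvalues at a symmetric equilibrium come in pairs $\pm\lambda$. A simple
purely imaginary spectrum therefore survives reversible perturbations. Such
\emph{elliptic} equilibria occur for an open set of systems, and their
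stability cannot be decided by linearization.

\subsection{What KAM Theory Says about Stability}

Near an elliptic equilibrium with rationally independent frequencies, a
reversible system is formally equivalent to
$\dot w_j=i\nu_j(|w_1|^2,\ldots,|w_n|^2)w_j$ with real $\nu_j$. All the
amplitudes are thus formal integrals. Under nondegeneracy conditions, the
reversible KAM theory gives invariant $n$-tori filling most of a neighborhood
of the equilibrium, as well as tori of lower dimensions
\cite{BH95,BHS96,M67,S86,S98}. Sevryuk's paper \cite{S12}, which is our
starting point, carried the lower dimensional theory over to the so-called
context~2. There the involution does not forbid a drift away from a symmetric
torus, and external parameters have to be spent to cancel this drift.

These results describe the motions that stay. They leave open whether
\emph{all} the motions stay, that is, whether the equilibrium is Lyapunov
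stable. For $n=1$ it is a center. For $n=2$, the tori with a fixed frequency
ratio form hypersurfaces which, under a sign condition, enclose the equilibrium
and make it stable; see Matveev \cite{Ma95} and the survey \cite{S98}. For
$n\geq 3$, KAM tori form no such barrier.

\subsection{Arnold's Conjecture and Its Reversible Counterpart}

Arnold conjectured that an elliptic equilibrium of a generic Hamiltonian system
with $n\geq 3$ degrees of freedom is Lyapunov unstable, unless the quadratic
part of the Hamiltonian is definite \cite{A94,FK18}. Douady \cite{Do88} proved
that unstable elliptic points are dense in the smooth category. Analytic
examples were found by Fayad \cite{Fa23}. Recently Fayad, Paradela, Saprykina,
and Seara \cite{FPSS} obtained density in the analytic category for $n\geq 5$,
assuming an announced theorem on approximation by locally integrable
Hamiltonians. For resonant elliptic points, see \cite{KMV04}.

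Genericity asks for more than density. A Baire argument needs orbits that reach
a distance which does not shrink with the size of the perturbation. At a fixed
distance, the system has resonances that no small perturbation can remove, and
the orbits must get through them. As far as we know, generic instability of
non-resonant elliptic equilibria in the $C^\infty$ topology has been proved
neither for Hamiltonian nor for reversible systems.

We prove it for reversible systems. \emph{For $n\geq 3$ and a residual set of
$C^\infty$ reversible vector fields, every symmetric equilibrium is Lyapunov
unstable} (Theorem~\ref{theq}). Instability is also generic among the fields
with a prescribed Taylor series at the equilibrium, for instance one with
Diophantine frequencies, or that of a positive definite Hamiltonian. Generic
equations~\eqref{eqNewton} have no stable equilibrium at all
(Theorem~\ref{thNewton}). We do not settle the analytic case, the case $n=2$,
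or the Hamiltonian conjecture itself.

\subsection{The Mechanism}

On a symmetric quasi-periodic torus, reversibility makes the mean drift of the
amplitudes vanish. A resonant torus, however, contains non-symmetric invariant
subtori, and on these the drift is unrestricted. Non-symmetric resonant orbits
were used by Gonchenko, Lamb, Rios, and Turaev \cite{GLRT14} to find attractors
near generic elliptic points of reversible maps. We use them for transport.

The orbit is steered along a Lyapunov family of cycles, with two transverse
modes slightly excited and locked in resonance in turn. In a thin tube around
the family, a $C^N$-small perturbation removes all but finitely many
resonances. (Cutting off the remainder of a normal form is the device of
\cite{Do88}.) Each remaining resonance is a wall across the tube. The main new
point is that such a wall has a door: the resonant terms vanish on a subspace
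where only one suitable mode is excited. The orbit switches off the other mode,
drifts through the wall inside this subspace, and switches the mode on again.

\subsection{Structure of the Paper}

Section~\ref{prel} contains a genericity lemma and the facts about symmetric
cycles that we need. Section~\ref{drift} turns a suitable path in the action
space into an orbit of a nearby system. Two normal forms are built in
Section~\ref{NF}. The main theorems are stated and proved in
Section~\ref{main}, and Section~\ref{tori} gives their counterpart for
invariant tori.

\section{Prolongations and Elliptic Cycles}\label{prel}

\subsection{Notation:\ Part~1}

Smooth means $C^\infty$. The manifold $\cM$ is second countable and has no
boundary; it need not be compact. We denote by $\fX$ the Fr\'echet space of
smooth reversible vector fields, with uniform convergence of all the
derivatives on compact sets. A \emph{cycle} is a periodic orbit other than an
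equilibrium. We write $\mT=\mR/2\pi\mZ$, $|k|=\sum|k_j|$ for integer vectors,
and $|w|$ for the Euclidean norm of $w\in\mC^d$. Throughout, $d=n-1$.

\subsection{Prolongations}

For open sets $U,V\subset\cM$, let $\fX(U,V)$ be the set of the fields in $\fX$
that have a forward orbit going from $U$ to $V$. This set is open. For compact
sets $A,B\subset\cM$ and a given field $X$, we write $A\to B$ if
$X\in\fX(U,V)$ for all neighborhoods $U\supset A$ and $V\supset B$. The
following lemma is a standard semicontinuity argument, cf.\ \cite{Ta71}.

\begin{lem}\label{lemBaire}
Every closed affine subspace $\fA\subset\fX$ has a residual subset $\fR(\fA)$
with the following property. Let $X\in\fR(\fA)$, let $A$ and $B$ be compact,
and suppose that $X$ lies in the closure of $\fA\cap\fX(U,V)$ for all
neighborhoods $U\supset A$ and $V\supset B$. Then $A\to B$.
\end{lem}

\begin{proof}
Take a countable base of the topology of $\cM$ closed under finite unions.
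Remove from $\fA$ the boundaries of the relatively open sets $\fA\cap\fX(U,V)$,
with $U$ and $V$ in the base. These boundaries are nowhere dense. It remains to
note that every neighborhood of a compact set contains a neighborhood from the
base.
\end{proof}

\subsection{Elliptic Cycles}

\begin{defn}\label{defell}
A symmetric cycle is \emph{elliptic} if the multipliers of its Poincar\'e map
are $1$ and $e^{\pm 2\pi i\nu_1},\ldots,e^{\pm 2\pi i\nu_d}$, where
$\nu\in\mR^d$ and
\begin{equation}
\langle k,\nu\rangle\notin\mZ \quad\text{for $k\in\mZ^d$, $0<|k|\leq 6$}.
\label{eqlow}
\end{equation}
An \emph{arc} of elliptic cycles is a smooth family $\Gamma_s$ of such cycles,
with $s$ in an open interval, that fills an embedded cylinder.
\end{defn}

We use two classical results.

\begin{thm}[Devaney \cite{De76}, see also \cite{S86}]\label{thDev}
\textup{(a)} Every elliptic cycle belongs to an arc, which contains all the
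nearby symmetric cycles of nearby period.

\textup{(b)} Suppose that a symmetric equilibrium $p$ has simple eigenvalues
$\pm i\omega_0$, $\omega_0>0$, and no other eigenvalue in $i\omega_0\mZ$. Then
$p$ lies on an invariant two-dimensional disc filled, apart from $p$, by a
nested one-parameter family of symmetric cycles. As the cycles shrink to $p$,
their periods tend to $2\pi/\omega_0$.
\end{thm}

\begin{lem}\label{lemFloq}
Let $\Gamma_s$ be an arc of elliptic cycles of $X$. A neighborhood of
$\bigcup_{a\leq s\leq b}\Gamma_s$ has coordinates
$(x,s,w)\in\mT\times\mR\times\mC^d$ in which the cycles are the circles
$\{s=\mathrm{const},\,w=0\}$, the involution is $G(x,s,w)=(-x,s,\bar w)$, and
$X=\varrho Y$. Here $\varrho=\varrho\circ G>0$, and $Y$ has the form
\begin{equation}
\dot x=1, \qquad \dot s=O(|w|), \qquad \dot w_j=i\nu_j(s)w_j+O(|w|^2).
\label{eqFloq}
\end{equation}
\end{lem}

\begin{proof}
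Each cycle meets $\Fix G$ at two points. Choose one of them smoothly in $s$,
and let $x$ be the time counted from this point, rescaled to period $2\pi$.
Then $G$ acts on the cylinder as $x\mapsto-x$.

Let $\phi^x$ be the linearized flow on the normal bundle of the cylinder. The
fiber at $x=0$ splits into $d$ planes invariant under $\phi^{2\pi}$. Give the
$j$th plane the complex structure in which $\phi^{2\pi}$ is multiplication by
$e^{2\pi i\nu_j(s)}$. Since $G$ conjugates $\phi^{2\pi}$ to its inverse, it
preserves this plane and is antilinear on it. Choose in it a $G$-fixed vector
$e_j\neq 0$ depending smoothly on $s$, and transport the complex structure by
$\phi^x$. The frame $e_j(x)=e^{-i\nu_jx}\phi^xe_j$ is $2\pi$-periodic and
satisfies $Ge_j(x)=e_j(-x)$. The exponential map of a $G$-invariant metric now
gives the coordinates, and $\varrho$ is the $x$-component of $X$.
\end{proof}

\section{Drift along Resonances}\label{drift}

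\subsection{Notation:\ Part~2}

In this section and the next one, we work in coordinates $(x,s,w)$ with
$G(x,s,w)=(-x,s,\bar w)$, and $d\geq 2$. A vector field is called
\emph{admissible} if it is reversible and has no $x$-component. Thus, the field
$\dot s=F^s$, $\dot w_j=F^j$ is admissible if and only if
\begin{equation}
F^s\circ G=-F^s, \qquad F^j\circ G=-\overline{F^j}.
\label{eqadm}
\end{equation}
Let $J_j=|w_j|^2$, and let $\partial_{\theta_j}$ be the field $\dot w_j=iw_j$.
For a smooth $\mR^d$-valued function $\nu(s,J)$, put
\[
\cN_\nu=\partial_x+\sum_{j=1}^d\nu_j(s,J)\partial_{\theta_j}.
\]
Only the first two modes will ever be excited. Accordingly, the \emph{action
space} is
\[
\cY=\bigl\{y=(s,J_1,J_2) \bigm| J_1\geq 0,\ J_2\geq 0\bigr\}\subset\mR^3.
\]
A function of $(s,J)$ is evaluated on $\cY$ by setting $J_j=0$ for $j\geq 3$.
We denote by $\cT_y$ the torus in the phase space that lies over $y\in\cY$; on
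it, $w_j=0$ for $j\geq 3$.

\subsection{Tracks}

\begin{defn}\label{deftrack}
A smooth embedding $y:[0,\ell]\to\cY$ is a \emph{track} for a field $Y$ and a
function $\nu$ if the following holds.
\begin{itemize}
\item[(T1)] $Y=\cN_\nu$ at every point of every torus $\cT_{y(u)}$.
\item[(T2)] The interval $[0,\ell]$ is covered by closed intervals
$U_1,\ldots,U_H$, numbered from left to right. Consecutive ones overlap in an
interval of positive length, and the others are disjoint. There are alternating
indices $l_h\in\{1,2\}$ such that, on $U_h$, one has $J_{l_h}>0$ and
$\nu_{l_h}\bigl(y(u)\bigr)$ is a rational constant $p_h/q_h$.
\item[(T3)] For $j=1,2$, the zero set of $r_j(u)=\sqrt{J_j(u)}$ is a finite
union of closed intervals in $(0,\ell)$. Just outside this set,
$r_j=e^{-1/v}$, where $v$ is the distance to the set.
\end{itemize}
\end{defn}

\begin{lem}\label{lemdrift}
Let $y$ be a track for $Y$, and fix $N\geq 1$ and a neighborhood of the tori
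over the track. There are admissible fields $F_\delta$ supported in this
neighborhood such that $\|F_\delta\|_{C^N}\to 0$ as $\delta\to 0$, and
$Y+F_\delta$ has an orbit going from $\cT_{y(0)}$ to $\cT_{y(\ell)}$.
\end{lem}

\begin{proof}
We prescribe the orbit first. For $0\leq t\leq\ell/\delta$, put $u=\delta t$
and
\begin{equation}
x=t, \qquad s=s(u), \qquad w_j=r_j(u)e^{i\theta_j(t)}, \qquad
\dot\theta_j=\nu_j\bigl(y(u)\bigr)+\delta b_j(u)
\label{eqcurve}
\end{equation}
for $j=1,2$, with $w_j=0$ for $j\geq 3$. The real function $b_j$ is to vanish
on the intervals $U_h$ with $l_h=j$. Then the phase
$\psi_h=q_h\theta_{l_h}-p_hx$ is constant while $u\in U_h$. We arrange that
this constant is $\pi/2$ modulo $2\pi$. For $h=1,2$, this is done by choosing
the initial phases. For $h\geq 3$, we include in $b_{l_h}$ a multiple of a
fixed bump function supported between $U_{h-2}$ and $U_h$, with integral in
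$[0,2\pi]$. The functions $b_j$ are bounded in $C^N$ uniformly in $\delta$.

Put $L=N\log(1/\delta)$. Let $\zeta_j(u)$ equal $1$ within distance $1/(2L)$ of
the zero set of $r_j$ and vanish beyond distance $1/L$, with
$\|\zeta_j\|_{C^N}=O(L^N)$. Define
\[
a_j=(1-\zeta_j)\,r_j'/r_j, \qquad f_j=\zeta_j\,r_j'\,e^{i\theta_j(u/\delta)}.
\]
Along the curve~\eqref{eqcurve}, $r_j'e^{i\theta_j}=a_jw_j+f_j$. By (T3), we
have $\|a_j\|_{C^N}=O(L^C)$ with $C$ depending only on $N$. On the support of
$\zeta_j$, the derivatives of $r_j$ up to order $N+1$ are $O(L^Ce^{-L})$, while
those of $e^{i\theta_j(u/\delta)}$ up to order $N$ are $O(\delta^{-N})$. Since
$e^{-L}=\delta^N$, we also have $\|f_j\|_{C^N}=O(L^C)$, after increasing $C$.

As the track is embedded, $u$ extends to a smooth function of $y$ near it. (At
the ends, first prolong the track and all the functions of $u$ slightly.) Let
$\chi_h(u)$ be a partition of unity subordinate to the intervals $U_h$. Near
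the tori over the track, put
\[
S=\sum_h\chi_h(u)\sin(q_h\arg w_{l_h}-p_hx).
\]
This function is smooth by (T2). It satisfies $S\circ G=-S$ and equals $1$ on
the curve~\eqref{eqcurve}. Let $\Theta(s,J)$ be a cutoff function, independent
of $\delta$, equal to $1$ on the track and supported close to it. Define
$F_\delta$ by
\begin{align*}
F^s&=\delta\,\Theta\,S\,s'(u), \\
F^j&=\delta\,\Theta\bigl(Sa_jw_j+S\re f_j+i\im f_j+ib_jw_j\bigr), \qquad j=1,2,
\end{align*}
and $F^j=0$ for $j\geq 3$. This field satisfies~\eqref{eqadm}, and its $C^N$
norm is $O(\delta L^C)$. By (T1), the curve~\eqref{eqcurve} is an orbit of
$Y+F_\delta$.
\end{proof}

\subsection{Staircases}

Condition (T2) is easy to achieve wherever the two frequencies are independent.

\begin{lem}\label{lemstair}
Let $(\nu_1,\nu_2)$ be a submersion of an open set $\cG\subset\mR^3$ into
$\mR^2$. Let $c:[t_0,t_1]\to\cG$ be a piece of an embedded smooth path, such
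that $(\nu_1,\nu_2)\circ c$ is an immersion. Suppose that near each end of the
piece, one of the functions $\nu_j\circ c$ is a rational constant. Then $c$ can
be modified inside $(t_0,t_1)$ so that the piece stays in $\cG$, the whole path
stays embedded, and $\nu_1$, $\nu_2$ are rational constants in turn on
overlapping intervals covering $[t_0,t_1]$, as in \textup{(T2)}.
\end{lem}

\begin{proof}
The line $\ker d\nu_1\cap\ker d\nu_2$ is nowhere tangent to $c$. Hence there is
a function $v$ near $c$ with $v\bigl(c(t)\bigr)=t$ whose differential does not
vanish on this line. In a thin tube around a slightly longer piece of the path,
$(\nu_1,\nu_2,v)$ are coordinates, and the path is a graph over the $v$-axis.
We take the tube so thin that it meets no other part of the path.

Cover $[t_0,t_1]$ by short intervals $U_h$ overlapping as in (T2). Choose the
parity of their number and the alternating indices $l_h$ to match the
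conditions at the two ends. Approximate $\nu_j\circ c$ uniformly by a smooth
function $n_j$ that coincides with it near the ends and is a rational constant
on each $U_h$ with $l_h=j$. The graph $t\mapsto\bigl(n_1(t),n_2(t),t\bigr)$ is
the required piece.
\end{proof}

\section{Two Normal Forms}\label{NF}

Let $Y$ be the field~\eqref{eqFloq}, with \eqref{eqlow} valid for $a\leq s\leq
b$, and fix $N\geq 1$. A \emph{small perturbation} of $Y$ will mean adding an
admissible field of arbitrarily small $C^N$ norm, supported in a given
neighborhood of the cylinder. We shall make finitely many of them, each chosen
after all the previous data are fixed. All the changes of coordinates will
commute with $G$, preserve $x$, and fix the points with $w=0$.

\subsection{The Homological Equation}

The commuting fields $\partial_x,\partial_{\theta_1},\ldots,
\partial_{\theta_d}$ generate an action of the torus $\mT^{1+d}$. We say that a
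complex vector field $R$ has \emph{harmonic} $\kappa=(k_0,k)\in\mZ^{1+d}$ if
$[\partial_x,R]=ik_0R$ and $[\partial_{\theta_j},R]=ik_jR$ for all $j$. Every
smooth field is the sum of its harmonics.

The average $\langle R\rangle$ of an admissible field over the torus action has
the form $\sum h_j(s,J)\partial_{\theta_j}$ with smooth real $h_j$. Indeed, an
invariant field has components $F^s(s,J)$ and $F^j=g_j(s,J)w_j$, smooth in $J$
by Whitney's theorem on even functions. Then \eqref{eqadm} forces $F^s=0$ and
$\re g_j=0$.

Put $D_\kappa=k_0+\langle k,\nu\rangle$. If $R$ has harmonic $\kappa$, then
\[
[\cN_\nu,R]=iD_\kappa R-\sum_j(R\nu_j)\,\partial_{\theta_j}.
\]
Where $D_\kappa\neq 0$, the equation $[\cN_\nu,W]=R$ therefore has exactly one
solution with harmonic $\kappa$, namely
\begin{equation}
W=\frac{R}{iD_\kappa}+\frac{1}{(iD_\kappa)^2}\sum_j(R\nu_j)\,\partial_{\theta_j}.
\label{eqhom}
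\end{equation}
Suppose that $R$ is an admissible field and that \eqref{eqhom} is applied to
each of its harmonics. By uniqueness and $G_*\cN_\nu=-\cN_\nu$, the resulting
field $W$ is real and satisfies $G_*W=W$. It has no $x$-component. Its time-one
map is thus a change of coordinates of the allowed kind, and it replaces $Y$
with $Y+[W,Y]+\cdots$.

\subsection{Normalization along the Cylinder}

\begin{lem}\label{lemNF1}
After small perturbations and a change of coordinates, there is $\eta>0$ such
that
\[
Y=\cN_\nu+R_1+\cdots+R_m \qquad\text{for $a\leq s\leq b$, $|w|<\eta$},
\]
where $m\geq 0$ and the following holds. There are disjoint closed intervals
$I_1<\cdots<I_m$ in $(a,b)$ with interior points $s_i$, nonzero vectors
$\kappa^i\in\mZ^{1+d}$, and indices $l_i\in\{1,2\}$. The field $R_i$ is
admissible, vanishes for $s\notin I_i$, and has only harmonics in
$\mZ\kappa^i\setminus\{0\}$. Write $D_i=D_{\kappa^i}$, $l=l_i$, and
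$w'=(w_j)_{j\neq l}$. Then
\begin{itemize}
\item[(a)] $D_i(s_i,0)=0$, and $\partial_sD_i\neq 0$ for $s\in I_i$,
$|w|<\eta$;
\item[(b)] $R_i=O(|w'|^3)$;
\item[(c)] $d\nu_1\wedge d\nu_2\neq 0$ on $\cY$ for $a\leq s\leq b$,
$|w|<\eta$;
\item[(d)] on the plane of the variables $(s,J_l)$, one has
$d\nu_l\wedge dD_i\neq 0$ and $d\nu_1\wedge d\nu_2\neq 0$ at the point
$(s_i,0)$.
\end{itemize}
\end{lem}

\begin{proof}
\emph{General position.} A small perturbation replaces $\nu(s)$ with
$\nu(s)+c+c's$, where $c,c'\in\mR^d$ are small, and keeps~\eqref{eqlow}. Choose
$c'$ so that $\partial_s(\nu_1,\nu_2)\neq 0$ on $[a,b]$. This excludes only a
null set of values of $c'$.

Consider the vectors $\kappa\neq 0$ with $|k|\leq N+2$. Only finitely many of
the functions $D_\kappa(s)$ can vanish on $[a,b]$. By Sard's theorem, for
almost every $c$, all their zeros are simple and differ from $a$ and $b$. For
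almost every $c$, moreover, two non-proportional vectors give no common zero.
Indeed, if their $k$-parts are independent, a common zero forces the projection
of $c$ to a plane to lie on a smooth curve. If the $k$-parts are dependent, a
common zero is impossible.

We get finitely many resonant points $s_1<\cdots<s_m$. The vectors resonant at
$s_i$ are multiples of one primitive vector $\kappa^i=(k_0^i,k^i)$, and
$|k^i|\geq 7$ by~\eqref{eqlow}. Choose disjoint intervals $I_i$ around the
points $s_i$ on which $\partial_sD_i\neq 0$, and functions $\chi_i(s)$
supported in $I_i$ and equal to $1$ near $s_i$.

\emph{Normalization.} Say that a field has weight $\mu$ if its $s$-component
and its $w$-components are homogeneous in $(w,\bar w)$ of degrees $\mu$ and
$\mu+1$, respectively. Weights add under brackets. The part of $Y$ of weight
$0$ is $\cN_{\nu(s)}$, and the harmonics of weight $\mu$ satisfy
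$|k|\leq\mu+2$.

For $\mu=1,\ldots,N$ in turn, let $R_\kappa$ be the harmonics of the part of
$Y$ of weight $\mu$. For $\kappa\neq 0$, apply~\eqref{eqhom}, with
$\nu=\nu(s)$, to
\[
\Bigl(1-\sum_{i:\,\kappa\in\mZ\kappa^i}\chi_i\Bigr)R_\kappa .
\]
The divisor does not vanish on the support of this field, and it grows with
$|k_0|$. So the solutions add up to a smooth field $W$ of weight $\mu$. Its
time-one map does not affect lower weights. In weight $\mu$, it leaves only the
average and the terms $\chi_iR_\kappa$ with
$\kappa\in\mZ\kappa^i\setminus\{0\}$. After $N$ steps,
\begin{equation}
Y=\cN_{\nu(s,J)}+R_1+\cdots+R_m+O(|w|^{N+1}).
\label{eqrem}
\end{equation}

\emph{The choice of $l_i$.} Let $l\in\{1,2\}$ be an index with
$|k^i_l|\leq|k^i_{3-l}|$. Then $\sum_{j\neq l}|k^i_j|\geq|k^i|/2$, so this sum
is at least $4$. A monomial vector field with harmonic $(k_0,k)$ has degree at
least $\sum_{j\neq l}|k_j|-1$ in $(w',\bar w')$. This proves~(b).

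\emph{The twist.} A small perturbation adds $AJ$ to $\nu$, where $A$ is a small
constant matrix. It changes nothing else in~\eqref{eqrem}. For fixed $s$, the
condition in (c) fails at $J=0$ only if both $\partial_{J_1}(\nu_1,\nu_2)$ and
$\partial_{J_2}(\nu_1,\nu_2)$ are multiples of
$\partial_s(\nu_1,\nu_2)\neq 0$. These are two conditions on $A$. Since $s$ is
one-dimensional, almost every $A$ avoids them for all $s$.

The two determinants in (d) are affine functions of $A$, with linear parts
\[
\partial_s\nu_l\sum_jk^i_jA_{jl}-\partial_sD_i\,A_{ll}
\qquad\text{and}\qquad
\partial_s\nu_1\,A_{2l}-\partial_s\nu_2\,A_{1l}.
\]
The first one is nonzero because $\partial_sD_i\neq 0$ and $k^i_j\neq 0$ for
some $j\neq l$. The second one is nonzero because
$\partial_s(\nu_1,\nu_2)\neq 0$. So (d) holds for almost every $A$. By
continuity, (a) and (c) hold for small $\eta$.

Finally, multiply the remainder in~\eqref{eqrem} by a $G$-invariant cutoff
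function that equals $1$ for $|w|\leq\eta$, $a\leq s\leq b$, and vanishes for
$|w|\geq 2\eta$. Subtract the product from $Y$. Its $C^N$ norm is $O(\eta)$.
\end{proof}

\subsection{Normalization along the Faces}

Call the set $\{s\in I_i,\ w'=0,\ |w|<\eta\}$ the $i$th \emph{face}. By (b),
$Y=\cN_\nu$ on the whole face, including the points where $D_i=0$. Away from
these points, integrability can be extended to a neighborhood of the face.

\begin{lem}\label{lemNF2}
For each $i$, let $K_i$ be a compact subset of the $i$th face, invariant under
$\mT^{1+d}$, on which $D_i\neq 0$. After a change of coordinates and a small
perturbation, both trivial on the faces and for $s\notin\bigcup I_i$, there is
a smooth function $\tnu(s,J)$ such that $Y=\cN_{\tnu}$ on the faces and in a
neighborhood of each $K_i$. One has $\tnu=\nu$ for $s\notin\bigcup I_i$, and
$\tnu-\nu$ vanishes on the faces together with its differential.
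\end{lem}

\begin{proof}
The intervals $I_i$ can be treated separately. Near $I_i$, write
$Y=\cN_{\tnu}+R$ with $\cN_{\tnu}=\langle Y\rangle$. Initially $\tnu=\nu$ and
$R=R_i$. Suppose that $R$ has harmonics in $\mZ\kappa^i$, vanishes for
$s\notin I_i$, and is $O(|w'|^\mu)$ near $K_i$, where $\mu\geq 3$.

Let $\beta(s,J)$ be a cutoff function equal to $1$ near $K_i$ and supported in
a small neighborhood of $K_i$, where this estimate holds and $D_i\neq 0$. Solve
$[\cN_{\tnu},W]=\beta R$ by~\eqref{eqhom}. The divisors are nonzero integer
multiples of $D_i$, so $W$ is smooth. It is $O(|w'|^\mu)$, has harmonics in
$\mZ\kappa^i$, and vanishes for $s\notin I_i$.

The time-one map of $W$ changes $Y$ by $-\beta R+O(|w'|^{2\mu-1})$. It commutes
with the subgroup of $\mT^{1+d}$ annihilated by $\kappa^i$, so the harmonics
stay in $\mZ\kappa^i$. The induction hypothesis now holds with $2\mu-1$ in
place of $\mu$. Since $\langle\beta R\rangle=0$, the average $\langle Y\rangle$
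has changed by $O(|w'|^5)$. Hence $\tnu$ has changed by $O(|w'|^4)$, which does
not affect its values or its differential in $(s,J)$ on the face.

After finitely many steps, $R=O(|w'|^{N+1})$ near $K_i$. Subtract from $Y$ the
field $\beta\,\beta_0(|w'|/\eta')R$, where $\beta$ is as above and $\beta_0$ is
a cutoff function equal to $1$ near zero. Its $C^N$ norm is $O(\eta')$.
\end{proof}

\section{Instability of Cycles and Equilibria}\label{main}

We begin with a connecting theorem. It holds for every reversible vector field,
without any twist condition.

\begin{thm}\label{thcon}
Let $n\geq 3$, and let $\Gamma_s$ be an arc of elliptic cycles of $X\in\fX$.
Fix two parameter values $a$ and $b$, neighborhoods $U\supset\Gamma_a$ and
$V\supset\Gamma_b$, and a neighborhood $\cO$ of the part of the cylinder
between these cycles. For every $N$, there are fields $F\in\fX$ with compact
support in $\cO$ and arbitrarily small $C^N$ norm such that $X+F\in\fX(U,V)$.

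Consequently, if $X\in\fR(\fX)$, then $\Gamma_a\to\Gamma_b$, and every elliptic
cycle of $X$ is Lyapunov unstable.
\end{thm}

\begin{proof}
We may assume that $a<b$. Pass to the coordinates of Lemma~\ref{lemFloq} inside
$\cO$. The fields $X+\varrho F$ and $Y+F$ have the same oriented orbits, so it
suffices to perturb $Y$. Apply Lemma~\ref{lemNF1}. By Lemma~\ref{lemdrift}, we
only have to find, after a small perturbation, a track that starts close to
$(a,0,0)$ and ends close to $(b,0,0)$.

\emph{Step 1: a door in each wall.} Fix $i$, put $l=l_i$, and consider the
half-plane $P_i=\{J_{3-l}=0\}\subset\cY$. By (a), the equation $D_i=0$ defines
in $P_i$, near $(s_i,0)$, a graph over the $J_l$-axis. By (d), the function
$\nu_l$ is not constant along this graph. So the graph has a point, close to
$(s_i,0)$ and with $J_l>0$, at which $\nu_l$ is rational.

Let $A_i\subset P_i$ be a short closed arc of the level curve of $\nu_l$, with
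this point in its interior. By (d), both $D_i$ and $\nu_{3-l}$ have nonzero
derivatives along $A_i$. Thus one end $y_i^-$ of $A_i$ lies to the left of the
graph, and the other end $y_i^+$ lies to the right. Draw two segments parallel
to the $s$-axis: from $y_i^-$ to the left end of $I_i$, and from $y_i^+$ to the
right end of $I_i$. By (a), $D_i\neq 0$ on them. Let $K_i$ be the union of the
tori over these two segments, and apply Lemma~\ref{lemNF2}.

\emph{Step 2: the integrable region.} Consider the points $y\in\cY$ with
\[
a<s<b, \qquad J_1>0, \qquad J_2>0, \qquad J_1+J_2<\eta^2 .
\]
Let $\cG$ be the interior of the set of such points for which $Y=\cN_{\tnu}$ on
$\cT_y$ and $d\tnu_1\wedge d\tnu_2\neq 0$. By (c) and Lemma~\ref{lemNF2}, the
set $\cG$ contains all such points with $s\notin\bigcup I_i$, and all those
sufficiently close to the segments of Step~1.

Hence the points of $\cG$ near $y_i^+$ and those near $y_{i+1}^-$ lie in one
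component of $\cG$: one follows the first segment slightly off $P_i$, crosses
the convex region over the gap between $I_i$ and $I_{i+1}$, and follows the
second segment slightly off $P_{i+1}$. In the same way, points near $(a,0,0)$
are joined in $\cG$ to points near $y_1^-$, and points near $y_m^+$ are joined
to points near $(b,0,0)$. If $m=0$, the two ends are joined directly.

\emph{Step 3: the track.} The level surface of $\tnu_l$ that contains $A_i$ is
transverse to $P_i$. Take on it coordinates $(u,J_{3-l})$ in which $A_i$ is
given by $u_-\leq u\leq u_+$, $J_{3-l}=0$, with $u_\pm$ corresponding to
$y_i^\pm$. Prolong $A_i$ a little at both ends, within this surface, by the
graph
\[
J_{3-l}=e^{-2/v}, \qquad v=\operatorname{dist}\bigl(u,[u_-,u_+]\bigr).
\]
Call the resulting path the $i$th \emph{bridge}. Along it, $J_l>0$ and $\tnu_l$
is a rational constant, and conditions (T1) and (T3) hold. The two added pieces
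lie in $\cG$, and $(\tnu_1,\tnu_2)$ restricts to an immersion on them.

Choose two short paths in $\cG$, close to $(a,0,0)$ and to $(b,0,0)$, along
which $\tnu_1$ is a rational constant and $\tnu_2$ has nonzero derivative. By
Step~2, these paths and the bridges can be joined in order by connecting pieces
in $\cG$, to form one smooth path. In $\mR^3$, a path in general position has
no self-intersections and is nowhere tangent to a given line field. We may
therefore assume that the whole path is embedded and that $(\tnu_1,\tnu_2)$
restricts to an immersion on every connecting piece.

Now apply Lemma~\ref{lemstair} to each connecting piece, prolonged slightly
into the two adjacent paths. The result is a track for $Y$ and $\tnu$. This
proves the first assertion.

Letting $N\to\infty$, we see that $X$ lies in the closure of $\fX(U,V)$. The
second assertion follows from Lemma~\ref{lemBaire} and
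Theorem~\ref{thDev}(a).
\end{proof}

Call a symmetric equilibrium \emph{weakly non-resonant} if its eigenvalues are
$\pm i\omega_0,\ldots,\pm i\omega_d$ with $\omega_0>\cdots>\omega_d>0$, and the
vector $\nu=(\omega_1,\ldots,\omega_d)/\omega_0$ satisfies~\eqref{eqlow}. Every
elliptic equilibrium with rationally independent frequencies has this property.
The main result of the paper is the following.

\begin{thm}\label{theq}
Let $n\geq 3$.
\begin{itemize}
\item[(i)] For a residual set of fields in $\fX$, every symmetric equilibrium
is Lyapunov unstable.
\item[(ii)] Let $p$ be a weakly non-resonant symmetric equilibrium of
$X_0\in\fX$. Let $\fA\subset\fX$ consist of the fields that have the same
Taylor series at $p$ as $X_0$. For a residual set of fields in $\fA$, the
equilibrium $p$ is Lyapunov unstable.
\end{itemize}
\end{thm}

\begin{proof}
Let $p$ be a weakly non-resonant equilibrium of a field $X$.
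Theorem~\ref{thDev}(b) gives symmetric cycles $\Gamma_s$, $0<s<s_*$, shrinking
to $p$ as $s\to 0$. Their monodromy operators tend to
$\exp\bigl(2\pi\,DX(p)/\omega_0\bigr)$. So the multipliers of their Poincar\'e
maps tend to the distinct numbers $1$ and $e^{\pm 2\pi i\omega_j/\omega_0}$,
$1\leq j\leq d$.

The set of multipliers of a symmetric cycle is invariant under complex
conjugation and under inversion. Hence, for small $s$, one multiplier equals
$1$ and the others lie on the unit circle. Condition~\eqref{eqlow} is open.
After decreasing $s_*$, the cycles are therefore elliptic, and they form an arc
by Theorem~\ref{thDev}(a).

Fix $b\in(0,s_*)$. For every $a\in(0,b)$, Theorem~\ref{thcon} applies with a
relatively compact neighborhood $\cO$ whose closure does not contain $p$. The
perturbations then vanish near $p$ and do not change the Taylor series. By
Lemma~\ref{lemBaire}, if $X\in\fR(\fX)$ or $X\in\fR(\fA)$, then
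$\Gamma_a\to\Gamma_b$ for all these $a$. So every neighborhood of $p$ contains
a point whose forward orbit comes arbitrarily close to the fixed cycle
$\Gamma_b$, and $p$ is unstable. This proves~(ii).

For (i), it remains to show that, generically, every symmetric equilibrium
either is weakly non-resonant or has an eigenvalue with positive real part. In
the latter case it is unstable. Fix a compact set $C\subset\Fix G$, and
consider the fields for which this alternative holds at all the equilibria in
$C$. They form an open set.

To see that it is dense, note that the restriction of a reversible field to
$\Fix G$ is an arbitrary section of the $(-1)$-eigenbundle of $DG$, which has
rank $n=\dim\Fix G$. After a small perturbation, this section has finitely many
zeros near $C$, all nondegenerate. At such a zero, in coordinates where $G$ is
linear and diagonal, the linear part of the field is
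$\left(\begin{smallmatrix}0&B_1\\B_2&0\end{smallmatrix}\right)$. Its
eigenvalues are the square roots of those of $B_1B_2$. We can perturb $B_2$
freely, and so achieve the alternative. It remains to exhaust $\Fix G$ by
countably many compact sets.
\end{proof}

The second-order structure of Newton's equations does not change the
conclusion.

\begin{thm}\label{thNewton}
Let $n\geq 3$. For a residual set of smooth forces $\cF$ even in the
velocities, no equilibrium of~\eqref{eqNewton} is Lyapunov stable.
\end{thm}

\begin{proof}
Take $\cM=\mR^{2n}$ and $G(q,v)=(q,-v)$. Equations~\eqref{eqNewton} form the
closed affine subspace $\fA\subset\fX$ defined by $\dot q=v$. Let $X\in\fA$,
and let $X'=X+F$ be a perturbation given by Theorem~\ref{thcon}. Its
$q$-component $P(q,v)$ is odd in $v$, is $C^N$-close to $v$, and equals $v$
outside a compact set.

So $\Psi(q,v)=\bigl(q,P(q,v)\bigr)$ is a diffeomorphism close to the identity
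and commuting with $G$. The field $\Psi_*X'$ belongs to $\fA$ and is
$C^{N-1}$-close to $X$. If Theorem~\ref{thcon} was applied to slightly smaller
neighborhoods, then $\Psi_*X'\in\fX(U,V)$. The proof of Theorem~\ref{theq}(i)
now works with $\fR(\fA)$ in place of $\fR(\fX)$. In its last step, $B_1$ is
the identity and $B_2=\partial_q\cF$ can still be perturbed freely.
\end{proof}

The hypothesis $n\geq 3$ supplies the two transverse modes needed both for the
staircases and for the doors. Smoothness is used in the cutoff functions, and
we do not know how to avoid them in the analytic category. The argument has no
direct Hamiltonian version, because the energy changes along a Lyapunov family.

\section{Instability of Invariant Tori}\label{tori}

In this section, the dimensions of $\cM$ and $\Fix G$ are arbitrary. A family
of tori with proportional frequency vectors crosses no resonance, and the
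counterpart of Theorem~\ref{thcon} is much simpler.

\begin{thm}\label{thtori}
Let $X\in\fR(\fX)$, $k\geq 2$, and $\omega\in\mR^k$. Let
$\Phi:\mT^k\times[a,b]\to\cM$ be a smooth embedding such that
$G\Phi(\xi,s)=\Phi(-\xi,s)$ and such that $X$ is tangent to its image and has
there the form
\[
\dot\xi=\lambda(s)\omega, \qquad \dot s=0 .
\]
Then $\Phi(\mT^k\times\{s'\})\to\Phi(\mT^k\times\{s''\})$ for all
$s',s''\in[a,b]$. In particular, each of these tori is Lyapunov unstable.
\end{thm}

\begin{proof}
Choose a rational vector $\omega'$ close to $\omega$, and
$j\in\mZ^k\setminus\{0\}$ with $\langle j,\omega'\rangle=0$. The field
\[
F=\lambda(s)(\omega'-\omega)\partial_\xi+
\delta\sin\langle j,\xi\rangle\,\partial_s
\]
on the image of $\Phi$ is reversible. It is small in any given $C^N$ norm if
first $\omega'-\omega$ and then $\delta$ are small. Extend it to a compactly
supported field on $\cM$ that is still small in $C^N$, and replace the
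extension with $(F-G_*F)/2$. Along the orbits of $X+F$ in the image of $\Phi$,
the phase $\langle j,\xi\rangle$ is constant. When it equals $\pm\pi/2$, one
has $\dot s=\pm\delta$. Now apply Lemma~\ref{lemBaire}.
\end{proof}

Such families are common in the reversible context~1. For small smooth
reversible perturbations of $\dot x=y$, $\dot y=0$, with $x\in\mT^k$ and $y$ in
a domain of $\mR^k$, the KAM tori depend smoothly, in Whitney's sense, on a
frequency vector that ranges over a union of radial segments
\cite{BH95,BHS96}. For a generic perturbation and $k\geq 2$, all the tori of
these segments are thus unstable. The same applies to lower dimensional tori
whenever they form families with a common frequency vector inside one phase
space; in the analytic category, such families are given by
\cite[Theorem~3]{S12}. The families of the context~2 constructed in \cite{S12}
extend over the space of external parameters instead, and
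Theorem~\ref{thtori} does not concern them.

\end{document}
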